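\documentclass{amsart}
\usepackage{amssymb,amsmath}
\numberwithin{equation}{subsection}
\def\CD{{\mathcal D}}\def\CE{{\mathcal E}}\def\CG{{\mathcal G}}
\def\CH{{\mathcal H}}\def\CL{{\mathcal L}}\def\CM{{\mathcal M}}
\def\CO{{\mathcal O}}\def\CU{{\mathcal U}}
\def\C{{\mathbb C}}\def\Z{{\mathbb Z}}\def\PP{{\mathbb P}}
\def\dR{{\mathrm{dR}}}\def\B{{\mathrm B}}
\def\gr{\operatorname{gr}}\def\Res{\operatorname{Res}}
\def\Sym{\operatorname{Sym}}\def\re{\operatorname{Re}}
\def\iso{\buildrel\sim\over\rightarrow}
\def\rhe{\rho^\varepsilon}
\newtheorem*{thm}{Theorem}\newtheorem*{prop}{Proposition}
\newtheorem*{lem}{Lemma}\newtheorem*{cor}{Corollary}

\begin{document}
\title{$\CE$-Factors for Period Determinants in Any Dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section*{Introduction}

\subsection{} Let $X$ be a smooth quasi-projective complex variety of dimension $n$, $M$ a holonomic $\CD$-module on $X$, and $S\subset T^*X$ its characteristic variety. Write $B(M)$ for the analytic de Rham complex, viewed as a perverse sheaf. When $X$ is projective, the period isomorphism $\rho$ identifies the algebraic de Rham cohomology $H^\cdot_\dR(X,M)$ with $H^\cdot_\B(X,M):=H^\cdot(X,B(M))$.

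A point $x$ is {\it characteristic} for a 1-form $\nu$ if $\nu(x)\in S$. A {\it datum} is a quadruple $(X,M,Y,\nu)$, where $Y\subset X$ is a projective closed subset and $\nu$ is a regular 1-form on $X\setminus Y$ without characteristic points. The form may have arbitrary poles along $Y$, and $Y$ may have any dimension. For example, a rational form on a projective $X$ gives a datum, with $Y$ the set of its poles and characteristic points.

A datum has two $\varepsilon$-lines, both determined by a neighborhood of $Y$. The algebraic line $\CE_\dR(M)_{Y,\nu}$ is due to Patel \cite{P}, and the topological line $\CE_\B(M)_{Y,\nu}$ to Beilinson \cite{B1}. For projective $X$ and $Y=\sqcup Y_i$ they come with isomorphisms
$$\eta_?:\ \textstyle\bigotimes_i\CE_?(M)_{Y_i,\nu}\iso\det H^\cdot_?(X,M),\qquad ?=\dR,\B .$$

\subsection{} For $n=1$, Beilinson \cite[5.4]{B2} constructed a $\Z$-torsor of {\it $\varepsilon$-period isomorphisms} $\rhe:\CE_\dR\iso\CE_\B$, carrying out a program of Deligne \cite{D}. Each of them is defined for holonomic modules on all analytic curves and has local nature. It is horizontal when $\nu$ varies, it is compatible with extensions and finite direct images, and on a compact curve it factorizes $\det\rho$. In \cite[0.6(i)]{B2} he asked for such a theory in higher dimension. We construct one.

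\begin{thm} Fix an $\varepsilon$-period isomorphism for curves. Then every datum, in any dimension, carries a canonical isomorphism
$$\rhe:\CE_\dR(M)_{Y,\nu}\iso\CE_\B(M)_{Y,\nu}$$
with the following properties.

(i) It is functorial for isomorphisms and multiplicative for extensions of modules.

(ii) It depends only on the \'etale germ of the datum along $Y$. It is multiplicative for disjoint unions of $Y$'s, and does not change when $Y$ is enlarged.

(iii) It is holomorphic in algebraic families of pairs $(Y,\nu)$.

(iv) For projective $X$ and $Y=\sqcup Y_i$ one has $\eta_\B\circ\bigotimes_i\rhe_{Y_i,\nu}=\det\rho\circ\eta_\dR$.

(v) On curves it is the given isomorphism. For closed $\nu$ it is compatible with finite direct images.
\end{thm}

There is no regularity assumption on $M$, and in (i)--(iv) there is no closedness or genericity assumption on $\nu$. The two lines are the determinants of homotopy points of $K(\C)$, and the fundamental groupoid of $K(\C)$ is that of graded lines. So $\rhe$ is a homotopy class of paths between those points.

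Suppose that $X,M,\nu$ and the $Y_i$ are defined over a subfield $k\subset\C$, and that $B(M)$ is defined over a subfield $k'$. Then $\CE_\dR,\eta_\dR$ are defined over $k$, and $\CE_\B,\eta_\B$ over $k'$. Computing (iv) in rational bases gives:

\begin{cor} For projective $X$ one has $[\det\rho]=\prod_i[\rhe_{Y_i,\nu}]$ in $\C^\times/k^\times k'^\times$.
\end{cor}

\subsection{} On curves the de Rham lines go back to \cite{D}, \cite{BBE}. A numerical product formula on curves was obtained in \cite{BDE} by Laumon's Fourier method \cite{L2}. In higher dimension, period determinants with regular singularities were computed in \cite{A}, \cite{LS}, \cite{ST}. Groechenig \cite{Gr} refined Patel's construction and compared it with that of \cite{BBE}. Related $\ell$-adic results are due to Takeuchi \cite{T} and Guignard \cite{Gu}. As far as we know, the lines of \cite{P} and \cite{B1} have not been compared for $n>1$, even for regular $M$.

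\subsection{} The article is organized as follows. In \S1 we recall the two lines. In \S2 we define $\rhe$ at an isolated characteristic point of a form $df$, by taking the direct image under $f$; the argument there is a variant of Laumon's.

A non-closed form admits no such reduction to curves. In \S3 we encode the variation of $\rhe$ along closed forms in a primitive local cohomology class $\kappa$ on $T^*X$. The product of $\kappa$ with the Liouville form then prescribes the variation along all forms. Lagrangian submanifolds detect primitive forms, a principle also used in the theory of valuations \cite{BB}.

In \S4 we treat arbitrary $Y$ on varieties with many closed regular 1-forms, by solving a Cousin problem on a linear space of forms. The product formula is deduced there from the one on an elliptic curve; compare the use of invariant forms in \cite{FK}. In \S5 we write any variety as a virtual sum of finite coverings with many forms. This uses a Brauer relation for $A_4$ and symmetric powers of curves.

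{\it Questions.} We do not prove the projection formula of (v) for non-closed forms. We do not classify all systems that satisfy the theorem, and we do not treat the higher homotopies of $K(\C)$.

\section{The two $\varepsilon$-lines}

\subsection{} Lines are $\Z$-graded super lines, and de Rham complexes lie in degrees $[-n,0]$. We allow $M$ to be a bounded holonomic complex, and $S$ to be any closed conic Lagrangian subvariety containing its characteristic variety. We shrink $X$ around $Y$ without comment.

A {\it family} over a smooth variety $T$ consists of a closed $Y\subset X\times T$, proper over $T$, and a relative form on its complement, such that every fiber is a datum. Both kinds of lines have the following mutually compatible structures.

(a) They are multiplicative for extensions of $M$'s. A scalar automorphism $c$ of $M$ acts on a line of degree $d$ as $c^d$.

(b) They depend only on the \'etale germ along $Y$, are multiplicative for disjoint unions, and do not change when $Y$ is enlarged. For $Y=X$ they equal $\det H^\cdot_?(X,M)$, which gives $\eta_?$.

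(c) In a family, $\CE_\dR$ is an algebraic line bundle and $\CE_\B$ is a local system.

(d) Let $\pi:X'\to X$ be projective, and let $(X',M',\pi^{-1}Y,\pi^*\nu)$ be a datum. Then its lines equal those of $(X,\pi_+M',Y,\nu)$.

We recall the constructions, to fix the conventions.

\subsection{}{\it The de Rham line} (\cite{P}; see also \cite[2.2]{Gr}). Choose a good filtration $F$ on $M$, and let $\CM=\oplus F_k\hbar^k$ be the Rees module. Then $\CG:=\Omega^n_X\otimes\CM/\hbar\CM$ is a coherent sheaf on $T^*X$ supported on $S$. We let the fiber coordinate $\xi_i$ act as $-\hbar\partial_i$.

The derived restriction of $\CG$ to the zero section is the associated graded of the de Rham complex. The sections $t\nu$, $t\in\mathbb A^1$, join it in $K(X\setminus Y)$ to $L\nu^*\CG=0$. This defines a point of the $K$-theory of $X$ with supports in $Y$, and $\CE_\dR$ is its image under $\det R\Gamma$.

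Two good filtrations are joined by a chain of adjacent ones. For adjacent filtrations the sheaves $\CG$ are extensions of the same two sheaves in opposite orders, which identifies the lines. Property (d) follows from the compatibility of $\gr$ with filtered direct images \cite{L1}, by base change to the sections $t\nu$.

If $\nu$ is regular along $Y$, then $\CE_\dR=\det R\Gamma(L\nu^*\CG)$, and $L\nu^*\CG$ is the reduction modulo $\hbar$ of
\begin{equation}\label{rees}
(\Omega^\cdot_X\otimes\CM[n],\ \hbar\nabla+\nu).
\end{equation}
Before reduction, this is a complex when $\nu$ is closed. We call a datum {\it isolated} if $Y$ is finite and $\nu$ is regular along $Y$. For isolated data the same description applies to holomorphic forms and holomorphic families.

\subsection{}{\it The Betti line} (\cite{B1}, normalized as in \cite[\S4]{B2}). The lines $\det R\Gamma(C,i_C^!B(M))$ form a measure on the relatively compact subanalytic sets $C$. Off $Y$, choose a family of tangent cones on which $\re\nu$ is negative, so wide that their polars miss $S$. It is needed only near the support of $M$. The lenses for this family are acyclic. This trivializes the measure off $Y$, and what remains is $\CE_\B$.

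In the situation of (d), the preimage of a lens for a sufficiently wide family is a lens for a suitable family on $X'$. The two lenses have the same cohomology, which gives (d).

For an isolated datum with $\nu=df$, the line is computed by Morse theory \cite[3.8]{B1}. At a point $x$ it is the determinant of the space of vanishing cycles
$$\Phi_x=R\Gamma_{\re f\le\re f(x)}(B(M))_x .$$
This description is compatible with (d). In a family of functions, $\CE_\B$ is the determinant of the local system of total vanishing cycles. The complex $\Phi_x$ lies in degree 0. By Kashiwara's index theorem \cite{K}, its dimension is the intersection number of the graph of $df$ with the characteristic cycle of $M$, which is $\deg\CE_\dR$.

\subsection{}{\it Curves.}\label{curves} Let $n=1$. After dropping the first terms of a good filtration and renumbering, we have $F_{-1}=0$, $F_0=M$ off the singular points, and $\nabla:\gr_j\iso\Omega^1\otimes\gr_{j+1}$ for $j\ge1$. Then
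$$F_0[\hbar]\longrightarrow\Omega^1\otimes(F_0[\hbar]+\hbar F_1[\hbar])$$
is a quasi-isomorphic subcomplex of \eqref{rees}, for each form $t\nu$, wherever that form is regular. Its terms do not depend on $t$. Hence $\CE_\dR$ is the relative determinant $\det(\Omega^1F_1/\nu F_0)$, and $\eta_\dR$ is computed by $\det R\Gamma(\Omega^1F_1)\otimes\det R\Gamma(F_0)^{-1}$.

These are the line and the isomorphism of \cite[2.5, 2.7]{B2} for the lattices $F_0$, $\Omega^1F_1$, in which we allow torsion; cf.\ \cite{Gr}. One may equally use a filtered complex that represents $M$.

The identification does not depend on the filtration. To see this, extend the germ to a compact curve and change the filtration at one point only: neither version of $\eta_\dR$ changes. The identification respects extensions, families and finite direct images, since both sides are computed by the same two-term complex. Thus the chosen $\rhe$ is an isomorphism between our lines on curves.

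\subsection{}\label{hom} Set $\Delta:=\CE_\B\otimes\CE_\dR^{-1}$. We look for a trivialization of $\Delta$; this includes showing that $\deg\Delta=0$.

A family $\nu$ over $T$ gives a family $c\nu$ over $\mathbb G_m\times T$. Its de Rham bundle is isomorphic to the pull-back from $T$. An isomorphism that is the identity at $c=1$ is unique up to an integral power of $c$. For isolated data, the grading of $\CG$ provides one. Together with the flat structure of $\CE_\B$, this identifies $\Delta_{c\nu}$ with $\Delta_\nu$ for $c$ near 1.

A trivialization of the lines $\Delta_{c\nu}$, $c\in\C^\times$, is {\it homogeneous} if it becomes $c^\lambda$ times a constant under this identification. The class of $\lambda$ in $\C/\Z$ is determined by the monodromy of $\CE_\B$, so it is locally constant in families. On curves $\rhe$ is homogeneous, because the $\varepsilon$-connection is translation invariant \cite[1.11]{B2}.

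\section{Isolated data: closed forms}

\subsection{}\label{formal} Let $f(x,q)$ be a holomorphic family of functions near $x_0$, with $f(x_0,0)=0$. Suppose that $df_0$ has no characteristic points near $x_0$, except possibly $x_0$ itself. Choose in turn a small closed ball $U$ around $x_0$, a small closed disc $D$ around $0$, and a small closed polydisc $Q$ of parameters. Put
$$\CU=\{(x,q)\in U\times Q:f(x,q)\in D\},\qquad A=\CO(Q),\qquad R=A((\hbar)).$$
Here $\CU$ is a Stein compact and $A$ is a regular Noetherian domain.

Let $H(M)$ be the $\hbar$-adic completion of the complex of sections over $\CU$ of the relative version of \eqref{rees}, for $\nu=d_xf$. Its reduction modulo $\hbar$ is perfect over $A$, with determinant $\CE_\dR$. So $H(M)$ is perfect over $A[[\hbar]]$.

A unit of $R$ is a power of $\hbar$ times a unit of $A[[\hbar]]$. Taking leading coefficients, we can therefore recover $\CE_\dR$ from $\det H(M)[\hbar^{-1}]$. For adjacent filtrations this gives the identification of 1.2.

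The commuting operators $\partial_q+\partial_qf/\hbar$ and $\hbar\partial_\hbar-f/\hbar$ define a flat connection on $H(M)[\hbar^{-1}]$. Write the connection form of the determinant along $Q$ in a frame, and keep its $\hbar^0$-term. A change of frame adds to this term the $d\log$ of the leading coefficient. So we get a connection on $\CE_\dR$, which we call the {\it $\varepsilon$-connection}.

\begin{lem} $H(M)[\hbar^{-1}]$ is a projective $R$-module of rank $\dim\Phi_{x_0}$, placed in degree $0$.
\end{lem}
\begin{proof} The leading coefficients of a non-zero $\partial_q$-stable ideal of $R$ form such an ideal of $A$, so they include 1. Thus $R$ has no non-trivial stable ideals. The Fitting ideals of the cohomology modules are stable, so these modules are projective.

To compute their ranks we may enlarge the family by all linear functions. For general $q$ the graph of $df_q$ then meets $S$ only where $\CG$ is Cohen--Macaulay. There the Koszul complex has cohomology in degree 0 only. The rank is given by 1.3.
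\end{proof}

\subsection{}{\it The local direct image.}\label{locdir} Let $g=(f,q):\CU\to D\times Q$. Let $t$ be the coordinate on $D$, and $\partial=\partial_t$. Write $M_Q=M\boxtimes\CO_Q$, and consider the direct image
$$N=Rg_*\big(\Omega^\cdot_X\otimes M_Q[\partial][n],\ \nabla-d_xf\,\partial\big).$$
We use the finiteness theorem for elliptic pairs \cite{SS}. It says that the direct image of a good $\CD$-module, restricted to a closed subanalytic set proper over the base, has good coherent cohomology, provided that the micro-support of the set meets the relative characteristic variety only in the zero section.

Near $\partial U$ our function is non-characteristic, and the relative characteristic variety is $S+\C\,df$. On the fiber $f_0=0$ the condition holds for small $U$, by the microlocal Bertini--Sard theorem \cite[8.3.12]{KS}. By compactness it holds on the nearby fibers.

The de Rham complex of $N$ is $Rg_*$ of that of $M_Q|_\CU$. By the estimates of \cite[5.4]{KS}, every non-zero covector in its micro-support is proportional to $dt-d_qf$, taken at a characteristic point. The micro-support is the characteristic variety \cite[11.3.3]{KS}. So $N$ is holonomic, it is smooth near $\partial D\times Q$, and the fibers $D\times\{q\}$ are non-characteristic.

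The vanishing cycles of the fiber $N_q$ at $t$ are $\oplus_{f_q(x)=t}\Phi_x$. Hence the cohomology modules of $N$ in non-zero degrees are smooth. A smooth module has trivial $\varepsilon$-lines for $dt$, and $\rhe=1$ on them. We may thus replace $N$ by $H^0N$, and we have $\CE_\B(N_q)_{dt}=\CE_\B(M)_{df_q}$ as local systems on $Q$.

Since the fibers are non-characteristic, $N$ has a good relative filtration $F_k=\sum_{j\le k}\partial^jF_0$. Define $H(N)$ as in \ref{formal}, for the function $t$.

\begin{lem} The substitution $\partial\mapsto-\hbar^{-1}$ induces a horizontal isomorphism $H(N)[\hbar^{-1}]\iso H(M)[\hbar^{-1}]$.
\end{lem}
\begin{proof} As our compacts are Stein, $\Gamma(D\times Q,N)$ is the top cohomology of $\Gamma(\CU,\Omega^\cdot_X\otimes M_Q)[\partial]$. The substitution maps it to $H(M)[\hbar^{-1}]$, compatibly with $\partial_q$.

The action of $\CO(D\times Q)$ raises neither the filtration of $M$ nor the degree in $\partial$. So the image of $\Gamma(F_0N)$ lies in a finitely generated $A[[\hbar]]$-submodule. The same is then true for the Rees module of $N$. The map kills the image of $\hbar\partial+1$, and so extends by continuity to $H(N)[\hbar^{-1}]$.

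The image contains the classes of all sections of $\Omega^n_X\otimes M_Q$, so the map is onto by Nakayama's lemma. Both modules are projective, and both have rank $\dim\Phi_{x_0}$.
\end{proof}

We have identified both $\varepsilon$-lines of $(M,df)$ with those of $(N,dt)$. We define $\rhe(M)_{x_0,df_0}:=\rhe(N_0)_{0,dt}$.

Restriction to smaller balls around the characteristic points with a given critical value maps $N_q$ to the sum of their local direct images. The cone has no vanishing cycles at that value, so it is smooth there. Thus the definition does not depend on $U$. For the same reason, the product of the $\rhe(M)_{x,df_q}$ over all $x\in U$ equals $\rhe(N_q)_{dt}$, taken over all of $D$.

\subsection{}\label{horiz}
\begin{prop} The isomorphism $\rhe$ is holomorphic on $Q$, and horizontal for the $\varepsilon$-connection.
\end{prop}
\begin{proof} By \ref{locdir} it suffices to treat $(N_q,dt)$. Extend $N$ to $\PP^1\times Q$ so that its only new singularity is a regular one at $\infty$, where it is the $*$-extension. Near $\infty$ the family is constant.

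By the product formula on $\PP^1$, our isomorphism is the quotient of $\eta_\B^{-1}\circ\det\rho\circ\eta_\dR$ by a constant factor at $\infty$. The map $\eta_\B$ is horizontal, and so is $\det\rho$ for the Gauss--Manin connection. It remains to treat $\eta_\dR$.

Let $N^0\subset N$ equal $N$ off $\infty$, and be a constant $t\partial$-stable lattice near $\infty$. Normalize the relative filtration as in \ref{curves}, and extend $F_0,F_1$ by $N^0$ outside $D$. The map $\partial+s:(N^0/F_0)[s]\to(N^0/F_1)[s]$ is bijective. Therefore
$$P:=R\Gamma\big(N^0[s]\xrightarrow{\partial+s}N^0[s]\big)=R\Gamma\big(F_0[s]\xrightarrow{\partial+s}F_1[s]\big).$$
The second expression shows that $P$ is perfect over $A[s]$, and that
\begin{equation}\label{const}
\det P=\det R\Gamma(F_1/F_0)\otimes_AA[s]=\CE_\dR\otimes_AA[s].
\end{equation}
By \ref{curves}, at $s=0$ this isomorphism is $\eta_\dR$ on every fiber, up to the constant line at $\infty$. So $\eta_\dR$ is holomorphic. Setting $s=\hbar^{-1}$ and extending scalars to $R$ turns $P$ into $H(N)[\hbar^{-1}]$. Again by \ref{curves}, the leading coefficient of \eqref{const} is then the identity of $\CE_\dR$.

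The first expression for $P$ shows that $\partial_q$ acts on it. In a frame of $\CE_\dR$, the connection form of $\det P$ is a polynomial in $s$. Its value at $s=0$ is the Gauss--Manin form, and its $\hbar^0$-term is the form of the $\varepsilon$-connection. These coincide.
\end{proof}

\subsection{}\label{closed} By construction, $\rhe$ is local and multiplicative for extensions. It equals 1 at a non-characteristic point, and on curves it is the given isomorphism.

It is also homogeneous. Replacing $f$ by $cf$ amounts to replacing $\hbar$ by $\hbar/c$. So the $\varepsilon$-connection along $c\partial_c$ is given, up to sign and an integer, by the constant term of the connection along $\hbar\partial_\hbar$. That term does not depend on $c$.

Finally, $\rhe$ is compatible with 1.1(d) whenever $\pi^*df$ has finitely many characteristic points over a neighborhood of $x_0$. Indeed, restrict from $\pi^{-1}(U)$ to small balls around those points. This maps the local direct image of $\pi_+M'$ to the sum of the local direct images of $M'$, with smooth cone. On the vanishing cycles and on the modules $H[\hbar^{-1}]$, the restriction induces the direct image isomorphisms, whose determinants give 1.1(d).

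\section{Isolated data: arbitrary forms}

\subsection{}{\it A digression on formal Lagrangians.}\label{dig} Let $\alpha$ be the Liouville form on $T^*X$, and $\omega=d\alpha$. Write $E$ for differentiation along the homotheties, both on $T^*X$ and on spaces of forms.

We work near a smooth point of $S$. A {\it test form} is a germ of a 1-form whose graph meets $S$ transversally, at a point which we denote by $p$.

Let $\Lambda$ be a finite collection of Lagrangian deformations $\Lambda_j$ of our germ of $S$ over $\C[[\hbar^{1/r}]]$. Suppose that each $\Lambda_j$ is equipped with a primitive $a_j$ of $\alpha|_{\Lambda_j}$. The graph of a test form meets $\Lambda_j$ in one formal point $p_j$. Writing $[\hbar]$ for the coefficient of $\hbar^1$, put
$$u_\Lambda(\nu)=-[\hbar]\sum_ja_j(p_j),\qquad w_\Lambda(df)=[\hbar]\sum_j(f-a_j)(p_j).$$
Thus $u_\Lambda$ is defined on all test forms, and $w_\Lambda$ on the closed ones.

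If $\Lambda_j$ has equations $z_1=\dots=z_n=0$, its fundamental class is $[\Lambda_j]=dz_1\cdots dz_n/(z_1\cdots z_n)$. Expand it in powers of $\hbar^{1/r}$, and set
$$\kappa=[\hbar]\sum_j[\Lambda_j]\in\CH^n_{[S]}(\Omega^n_{T^*X}).$$
Here $\CH_{[S]}$ is local cohomology with poles of finite order. Since the $\Lambda_j$ are Lagrangian, $\kappa$ is {\it primitive}: $\omega\wedge\kappa=0$.

Let $\Res_\nu$ denote pull-back by the graph of a form, or of a family of forms, followed by the residue along $X$. Let $\partial_g$ be the derivative along $f+\epsilon g$. Then
\begin{equation}\label{var}
\partial_gw_\Lambda=\Res_{df}(g\kappa),\qquad du_\Lambda=-\Res_\nu(\alpha\wedge\kappa),\qquad u_\Lambda(df)=(w_\Lambda-Ew_\Lambda)(df).
\end{equation}
The first formula holds because $p_j$ is a critical point of $f-a_j$. The second holds because $da_j=\alpha$. The third is the first one for $g=f$.

Let $h$ be a function on $S$. A further deformation of $\Lambda_1$ of order $\hbar$, with generating function $\pm h$, adds $h(p)$ to $w_\Lambda$. Since $\alpha|_S=0$, it changes $u_\Lambda$ by a function of $p$ alone. By \eqref{var} that function is $h-Eh$.

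\begin{lem} Let $L\subset T^*X$ be a submanifold of dimension $n-e$, where $e$ is $0$ or $1$. Let $\gamma\in\CH^{n+e}_{[L]}(\Omega^n)$ be primitive. Consider $e$-parameter families of closed forms whose total graph meets $L$ transversally at a point, the Lagrangian tangent plane at that point being general. Suppose that $\gamma$ always pulls back to zero as a class of relative forms. Then $\gamma=0$.
\end{lem}
\begin{proof} Let $z$ be a system of equations of $L$. The polar part of $\gamma$ of the highest order is $\sum_k\gamma_kz^{-k}$, where the $\gamma_k$ are primitive sections of $\Omega^n_{T^*X}|_L$. The functions $z$ restrict to coordinates on the total graph. So each $\gamma_k$ vanishes on a general Lagrangian plane, and hence on all of them. The Lagrangian $n$-vectors span the primitive part of the $n$th exterior power, which is an irreducible representation of the symplectic group. Therefore $\gamma_k=0$.
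\end{proof}

By \eqref{var}, local duality, and the case $e=0$, the function $w_\Lambda$ determines $\kappa$. It then determines $du_\Lambda$, and the values of $u_\Lambda$ on closed forms. The space of test forms is connected, so {\it $w_\Lambda$ determines $u_\Lambda$}. The correspondence is additive. It commutes with homotheties, which act on the collections $\Lambda$ after a rescaling of $\hbar$.

\subsection{}{\it The shape of $\rhe$ on closed forms.}\label{shape} Choose \'etale coordinates $x_i$ on $X$. Over a dense conic open subset of each component of $S$, the sheaf $\CG$ is a successive extension of vector bundles on $S$, of total rank $m$. For a test form, $\CE_\dR$ is the fiber at $p$ of the product of their determinants.

Choose a homogeneous rational section $e$ of that line bundle, and a homogeneous rational volume form on $S$. Let $J$ be the Jacobian at $p$ of the functions $\xi_i-\nu_i$ on $S$, with respect to this volume form. Let $b$ be a flat frame of $\CE_\B$. Put
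$$\sigma=e(p)J^{m/2},\qquad w=\log(\rhe(\sigma)/b).$$
The function $w$ is defined, locally, on closed test forms. By homogeneity, $Ew$ is a constant $\lambda$.

\begin{prop} Every point $p_0\in S$ has a neighborhood in $S$, and a hypersurface $\Sigma$ in it, with the following property. Locally off $\Sigma$ one has $w=w_\Lambda$ for some $\Lambda$. The resulting class $\kappa$ is meromorphic along $\Sigma$.
\end{prop}
\begin{proof} (a) A general Lagrangian plane meets the tangent cone of $S$ at $p_0$ only in the origin. So there is a function $f_0$ such that $p_0$ is isolated in the intersection of $S$ with the graph of $df_0$. Let $H$ be the module of \ref{formal} for the family $f_0+y\cdot x$, with $y\in Q\subset\C^n$. It is a completion of $\CM$ near $p_0$. The operator $-\hbar\partial_i-\partial_if_0$ of $\CM$ acts on it as $y_i$, and $x_i$ acts as $\hbar\nabla_{y_i}$. Over a general $y$, it is a direct sum indexed by the sheets of $S$.

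We apply the Turrittin--Levelt theorem with parameters (\cite{M}, \cite[\S3]{An}). It says that, off a hypersurface in $Q$ and after adjoining $\hbar^{1/r}$, a flat connection with poles along $\hbar=0$ is locally and formally a sum of exponential twists of regular connections. The coefficients of the exponents are algebraic over the field of meromorphic functions on $Q$.

A regular summand has a basis that is horizontal in the $y$-directions. So the part of $H[\hbar^{-1/r}]$ belonging to one sheet has a basis $e_1,\dots,e_m$ with
$$\nabla_ye_j=-\hbar^{-1}d_y\psi_j\cdot e_j,\qquad\psi_j=\sum_{0\le k<r}\psi_{jk}(y)\hbar^{k/r}.$$
Use $x$ and $y=\xi-df_0$ as coordinates on $T^*X$, and put
$$\Lambda_j=\{x=-\partial_y\psi_j\},\qquad a_j=f_0(x)+y\cdot x+\psi_j(y).$$
Then $\Lambda_j$ is a Lagrangian deformation of our sheet, and $da_j=\alpha$ on $\Lambda_j$.

(b) Let $df$ be any closed test form. The completion of $H$ at $p$ is that of $\CM$. So it computes the complex \eqref{rees} for $df$ and for its formal deformations. The lattice spanned by the $e_j$ is stable under $x$ and $y$, and it gives a frame $e_1\wedge\dots\wedge e_m$ of $\CE_\dR$.

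This lattice is joined to the one coming from $\CM$ by a chain of adjacent lattices, which does not depend on $f$. Off a hypersurface, the successive quotients in the chain are extensions of vector bundles on $S$. A test form sees only their fibers at $p$. Hence the ratio of $e_1\wedge\dots\wedge e_m$ to $e(p)$ is a function of $p$ alone.

On the $j$th summand, consider the functional given by the formal stationary phase expansion
$$\varphi(y)e_j\longmapsto\iint\varphi(y)\exp\big((f(x)-a_j(x,y))/\hbar\big)\,dx\,dy .$$
Integration by parts shows that it kills the image of $\hbar\nabla+df$. It is horizontal when $f$ varies. Its value on $e_j$ is
$$\text{const}\cdot\hbar^n\exp\big((f-a_j)(p_j)/\hbar\big)\,J_0^{-1/2}\,(1+O(\hbar^{1/r})).$$
Here $J_0=\det(1+(f-f_0)''\psi_{j0}'')$ is the Jacobian $J$ for the volume form $dy$.

So in the frame $e_1\wedge\dots\wedge e_m$ the $\varepsilon$-connection has the form $dw_\Lambda-\frac m2d\log J_0$. By \ref{horiz}, the difference $w-w_\Lambda$ is a function of $p$. We absorb it in a term $\hbar h(y)$ added to $\psi_1$, as in \ref{dig}.

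(c) On the family $f_0+y\cdot x$ we now have $dh=-dw$. The splitting of $H$ by sheets is defined over a finite extension of the field of meromorphic functions of $y$. So are the $\varepsilon$-connections of the summands, and the frames $\sigma$. Thus $dh$ has algebraic coefficients, as do the $\psi_{jk}$.

The class $\kappa$ involves only finitely many derivatives of $dh$ and of the $\psi_{jk}$. By \ref{dig} it is single-valued on $S\setminus\Sigma$. It is therefore meromorphic.
\end{proof}

\subsection{}\label{isol} For an arbitrary test form with $p\notin\Sigma$, we define
\begin{equation}\label{def}
\rhe(\sigma):=\exp(u_\Lambda+\lambda)\,b .
\end{equation}
By \eqref{var} this agrees with \S2 on closed forms.

The definition is single-valued. Transversality at $p$ means that a square block of the matrix $(\partial_i\nu_j)$ is invertible, and for closed forms this block is symmetric. For both kinds of forms, the first homology is detected by its determinant. So the monodromies of $\sigma$ and $b$, which agree on closed forms, agree everywhere.

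By \ref{dig}, \eqref{def} does not depend on $\Lambda$. A change of the coordinates or of the homogeneous frames adds to $w$ a function $h(p)$ with $Eh$ constant. It adds $h-Eh$ to $u_\Lambda$ and $Eh$ to $\lambda$, so it does not change $\rhe$. By the last paragraph of \ref{dig}, $\rhe$ is homogeneous and multiplicative for extensions.

\begin{prop} Formula \eqref{def} extends uniquely to a trivialization $\rhe$ of $\Delta$ for all isolated data, which is holomorphic in families and multiplicative for disjoint unions. It is \'etale local, homogeneous, and multiplicative for extensions. On closed forms it agrees with \S2.
\end{prop}
\begin{proof} Take a family of forms near one point, and enlarge it by all polynomial forms of degree $\le2$. For a general parameter, the graph meets $S$ transversally and off $\Sigma$. There $\rhe$ is defined as the product of the factors \eqref{def}. We show that it extends as an invertible holomorphic section. All other assertions then follow by continuity, since any two families through a given form lie in a common one.

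By Hartogs' theorem we may ignore subsets of codimension 2. Treating the intersection points separately, we are left with two types of smooth hypersurfaces in the parameter space:

(1) the graph has a simple tangency with $S$ at a point off $\Sigma$;

(2) the graph passes through a general point of a component of $\Sigma$, and its tangent plane meets neither the tangent space of $\Sigma$ nor any of the finitely many limits of tangent spaces of $S$ at that point.

Let $\sigma$ now denote the product, and $w,u$ the sums, over the intersection points near the special one. Then $\sigma^2$ is a meromorphic section of $\CE_\dR^{\otimes2}$, invertible off the hypersurface. The jets of each type form a connected set, and this set contains jets of closed forms. So the order of $\sigma^2$ along the hypersurface is the same for our family as for a closed one.

In case (1) the class $\kappa$ is regular, so $du$ and $dw$ are holomorphic by \eqref{var}. For a closed family, $\rhe$ is holomorphic and invertible by \ref{horiz}. So the order of $\sigma^2$ is zero, and \eqref{def} extends.

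In case (2) the order can be non-zero only if our component of $\Sigma$ lies in the conic algebraic set where $S$ is singular or the frames of \ref{shape} degenerate. In that event, multiply $e$ by a rational power of a homogeneous function vanishing on the component. This does not change $\rhe$, and we can choose the power so that the order becomes zero. Then $w$ is holomorphic in closed families, by \ref{horiz}.

Consider the obstruction $\delta\kappa\in\CH^{n+1}_{[\Sigma]}(\Omega^n)$ to extending $\kappa$ to a section of $\CH^n_{[S]}(\Omega^n)$ across $\Sigma$. It is primitive. Let $df_t$ be a one-parameter family that crosses the hypersurface transversally at $t=0$. For any function $g(x)$, the function $\Res_{df_t}(g\kappa)=\partial_gw$ is holomorphic in $t$. By transitivity of residues, for every $k\ge0$ we get
$$\Res_{x,t}\big(t^kg\,dt\wedge\delta\kappa\big)=\pm\Res_{t=0}\big(t^k\,\partial_gw\,dt\big)=0 .$$
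By local duality and the case $e=1$ of the lemma in \ref{dig}, we have $\delta\kappa=0$. So $\kappa$ is regular. Then $du=-\Res_\nu(\alpha\wedge\kappa)$ is holomorphic for every family, and \eqref{def} extends.
\end{proof}

\section{Varieties with many closed forms}

\subsection{}\label{rich} Let $V$ be a vector space of finite dimension $\ge3$, with a linear map to the closed regular 1-forms on $X$. We call $V$ {\it rich} if every irreducible subvariety of $X$ has a smooth dense open subset $Z$ with the following property: the map $V\to\oplus_{i=1}^3T^*_{x_i}Z$ is onto for three general points $x_i$ of any irreducible curve in $Z$.

We call $X$ rich if it has such a $V$. Richness is preserved when $V$ is enlarged, and under quasi-finite pull-back.

\begin{lem} Let $V$ be rich, and let $\nu$ be a regular form on an open subset of $X$. Consider the pairs $(v,c)\in V\oplus\C$ for which $v+c\nu$ has infinitely many characteristic points on that subset. They form a constructible set of codimension $\ge3$.
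\end{lem}
\begin{proof} Partition the open subset into strata $Z$ as above, so finely that $S$ lies in the union of their conormal bundles. For each stratum, consider the quintuples $(x_1,x_2,x_3,v,c)$ such that $V\to\oplus T^*_{x_i}Z$ is onto and $(v+c\nu)|_Z$ vanishes at each $x_i$. They form a variety of dimension $\dim V+1$. If $v+c\nu$ has a curve of characteristic points in $Z$, the fiber of this variety over $(v,c)$ has dimension $\ge3$.
\end{proof}

\subsection{}\label{cousin}
\begin{prop} On rich varieties, the $\rhe$ of \ref{isol} extends canonically to all data, and has properties (i)--(iii) of the theorem.
\end{prop}
\begin{proof} (a) {\it A line bundle.} Take a family $(Y_\tau,\nu_\tau)$, and let $\tau$ run over a small polydisc $T$ in its base. Consider the forms $v+c\nu_\tau$, parametrized by $T\times(V\oplus\C)$. Remove $T\times0$, and the closure of the set where there are infinitely many characteristic points off $Y_\tau$. Call the result $G$. It is conic, and by \ref{rich} its complement has codimension $\ge3$.

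Let $K$ be the union of $Y\times(V\oplus\C)$ and of all characteristic points of our forms. At a point of $G$, the projective set $Y_\tau$ is open and closed in the fiber of $K$. So over an \'etale neighborhood of that point, $K$ has an open and closed part that is proper over the base and has fiber $Y_\tau$. (Add to $K$ the boundary of a compactification of $X$, and use the Stein factorization.) We call this part a {\it cluster}. It is a family of data, so it has a line bundle $\Delta$.

Over $G$, two clusters differ locally by families of isolated data. Their bundles $\Delta$ are trivialized by \ref{isol}. Hence the bundles of the clusters glue to a holomorphic line bundle $\CL$ on $G$, with fibers $\Delta_{Y_\tau,v+c\nu_\tau}$.

Let $G_0\subset G$ be the locus where $c=0$, with the closure of the set of those $v$ having infinitely many characteristic points on $X$ removed. Its complement in $T\times V$ has codimension $\ge2$. On $G_0$ the clusters can be shrunk to isolated data, so \ref{isol} trivializes $\CL|_{G_0}$. In particular $\deg\CL=0$.

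(b) {\it This trivialization extends uniquely to a homogeneous holomorphic trivialization of $\CL$.} Removing an analytic subset of codimension $\ge3$ from a manifold changes neither $H^1(\CO)$ (Scheja's theorem \cite{Sch}) nor $H^2(\Z)$. So $\CL$ has an invertible section $s$.

Differentiating the identification of \ref{hom} gives, on each cluster, a lifting $\theta$ of $E$ to $\CL$. The gluing maps are homogeneous, so these liftings differ by constants. Thus $d(\theta s/s)$ is a well-defined closed 1-form on $G$. By Hartogs' theorem it equals $dh$, with $h$ holomorphic on $T\times(V\oplus\C)$. Solve $Eg=h(\tau,0)-h$, term by term in the Taylor series. Then $e^gs$ is homogeneous.

Now let $\varphi$ be the ratio of two homogeneous trivializations, over $G$ or over $G_0$. It extends to an invertible function on $T\times(V\oplus\C)$, respectively on $T\times V$. The function $E\varphi/\varphi$ is constant on the orbits of the homotheties, and vanishes on $T\times0$. So $\varphi$ depends on $\tau$ only. The case of $G_0$ lets us normalize $e^gs$, and the case of $G$ gives uniqueness.

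(c) {\it The definition.} The point $(\tau,0,1)$ need not lie in $G$. Still, $Y_\tau$ is open and closed in the fiber of $K$ over it, so there is a cluster near it. By Hartogs' theorem, the section from (b) extends to an invertible section of the bundle $\Delta$ of this cluster. We define $\rhe_{Y_\tau,\nu_\tau}$ as its value at $(\tau,0,1)$.

The same extension argument lets us restrict the section to one value of $\tau$, or to a smaller rich space. By continuity the restriction is homogeneous and normalized. So, by uniqueness, $\rhe$ depends neither on the family nor on $V$; two rich spaces are compared through their sum. This proves (iii).

An isomorphism or an extension of modules, a passage to an \'etale neighborhood, and a decomposition of $Y$ each give an isomorphism between the corresponding bundles $\CL$. This isomorphism respects $\theta$ up to constants, and respects the normalization. An enlargement of $Y$ gives such an isomorphism too, by the trivializations of \ref{isol} at the characteristic points that it absorbs. Uniqueness now gives (i) and (ii).

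For an isolated datum, \ref{isol} itself provides the section of (b). So the two definitions agree.
\end{proof}

\subsection{}\label{prod}
\begin{prop} Let $X$ be projective. Suppose that it has a rich space $V$ spanned by forms $\phi_i^*dz$, where the $\phi_i$ are morphisms to one elliptic curve with invariant form $dz$. Then (iv) holds on $X$.
\end{prop}
\begin{proof} By (ii) we may take $Y=X$. Then $\CL$ is the constant bundle with fiber $\det H^\cdot_\B\otimes(\det H^\cdot_\dR)^{-1}$, and its homogeneous trivialization is constant. So it suffices to check (iv) for one $v\in V$ with finitely many characteristic points.

The integral combinations $\sum k_i\phi_i^*dz$ are Zariski dense in $V$. So we can take $v=\phi^*dz$, where $\phi=\sum k_i\phi_i$. By \ref{closed}, the formula for $(M,v)$ is the formula for $(\phi_+M,dz)$ on the elliptic curve. The latter holds by \cite{B2}.
\end{proof}

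\subsection{}\label{v} Property (v) holds on rich varieties as well, again by the uniqueness in \ref{cousin}(b).

On a curve, the given $\rhe$ is a holomorphic homogeneous trivialization of $\CL$, and it is normalized by \ref{closed}.

Let $\pi:X'\to X$ be finite with $X$ rich, and use the same $V$ on both varieties. If $\nu$ is closed, then so are all the forms $v+c\nu$. By \ref{closed}, the isomorphisms 1.1(d) then identify the two bundles $\CL$, together with their normalizations.

\section{Descent}

\subsection{}{\it Virtual coverings.}\label{cov} A {\it virtual covering} of $X$ is a finite formal sum $\mathfrak p=\sum n_a[X_a]$, with $n_a\in\Z$. Here the $\pi_a:X_a\to X$ are finite flat morphisms from smooth varieties, and we require two conditions.

(C1) One has $\sum n_a[\pi_{a+}\CO]=[\CO]$ in the Grothendieck group of holonomic modules.

(C2) \'Etale locally on $X$, there is an isomorphism of $X$-schemes
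$$\coprod_{n_a>0}n_aX_a\ \simeq\ X\sqcup\coprod_{n_a<0}|n_a|X_a .$$

Pull-backs and fiber products of virtual coverings are again virtual coverings, provided that their terms are smooth.

\begin{lem} For $N\ge1$, the space $\PP^N$ has a virtual covering $\mathfrak z=\sum n_b[Z_b]$ in which each $Z_b$ is connected and has a non-constant morphism to one of two fixed elliptic curves.
\end{lem}
\begin{proof} In $A_4$, let $C_2$, $C_3$ be cyclic subgroups of orders 2 and 3, and $V_4$ the Klein subgroup. Evaluate permutation characters on elements of orders $1,2,3$. For $A_4/C_3$, $A_4/V_4$, $A_4/C_2$ the values are $(4,0,1)$, $(3,3,0)$, $(6,2,0)$. So the $A_4$-sets
$$A_4/C_3\sqcup A_4/V_4\qquad\text{and}\qquad\mathrm{pt}\sqcup A_4/C_2$$
give isomorphic representations. They are therefore isomorphic as sets with an action of any cyclic subgroup.

Take a 3-cycle $\gamma$ and an involution $\iota$. Let $C\to\PP^1$ be an $A_4$-covering with local monodromies $\gamma,\gamma,\gamma\iota,\iota$. By the Hurwitz formula, $C/C_3$ and $C/V_4$ have genus 1, and $C/C_2$ maps onto the second of them. Put $C_+=C/C_3\sqcup C/V_4$ and $C_-=C/C_2$.

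The coverings $C_+$ and $\PP^1\sqcup C_-$ of $\PP^1$ have isomorphic direct images of the constant sheaf. Since inertia groups are cyclic, they are also isomorphic over an \'etale neighborhood of any finite subset.

Addition of divisors makes the formal sums of finite schemes over the spaces $\PP^k=\Sym^k\PP^1$ into a graded ring. The series $\zeta(C')=\sum_k[\Sym^kC']$ turns disjoint unions of curves into products. Let $\mathfrak z$ be the part of degree $N$ of $\zeta(C_+)\zeta(C_-)^{-1}$.

The terms of $\mathfrak z$ are products of symmetric powers of our three curves. They are smooth and finite over $\PP^N$, and summation maps each of them onto one of the two elliptic curves.

The identity $\zeta(C_+)=\zeta(\PP^1)\zeta(C_-)$ holds near any divisor, which gives (C2). It holds globally for the direct images of the constant sheaves, since these are the symmetric powers of the direct images to $\PP^1$. By the Riemann--Hilbert correspondence this gives (C1).
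\end{proof}

\subsection{}\label{exist} Consider a datum and a virtual covering $\mathfrak p$, and put $M_a=L\pi_a^*M$. By (C1) and the projection formula,
\begin{equation}\label{rel}
[M]=\sum n_a[\pi_{a+}M_a].
\end{equation}
Let $S_{\mathfrak p}$ be the union of $S$ and of the covectors that pull back to a characteristic covector of some $M_a$. It contains the characteristic varieties of all modules in \eqref{rel}.

We call $\mathfrak p$ {\it adapted} if $\nu$ meets $S_{\mathfrak p}$ at only finitely many points of $X\setminus Y$. We then add these points to $Y$, so that every $(X_a,M_a,\pi_a^{-1}Y,\pi_a^*\nu)$ is a datum. We call $\mathfrak p$ {\it rich} if all the $X_a$ are rich.

Embed $X$ in a projective space, and compose with the fifth Veronese map to get $X\subset\PP^N$. For $g_1,\dots,g_r\in PGL_{N+1}$, let $\mathfrak r$ be the restriction to $X$ of the fiber product of the translates $g_i\mathfrak z$.

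\begin{lem} Let $r\ge12n+2$, and let the $g_i$ be very general. Then $\mathfrak r$ is an adapted virtual covering. Each of its terms has a rich space spanned by pull-backs of $dz$ from one elliptic curve. If $\mathfrak p$ is an adapted virtual covering given in advance, then so is $\mathfrak p\times_X\mathfrak r$.
\end{lem}
\begin{proof} (a) For the first and last assertions, it suffices to pass from $\mathfrak p$ to $\mathfrak p\times g\mathfrak z$ with $g$ general. By Kleiman's transversality theorem, the varieties $X_a\times_{\PP^N}gZ_b$ are smooth, and their maps to $X_a$ are non-characteristic for $M_a$.

Let $L\subset T^*\PP^N$ be the set of covectors that are killed by the differential of some $Z_b\to\PP^N$ at some point. It is isotropic, so $\dim L\le N$. At a new characteristic point $x$, there is a non-zero $\xi\in gL$ with $\nu(x)-\xi|_X\in S_{\mathfrak p}$.

The covectors $\xi$ that satisfy the last condition form a set of dimension $\le N$. The group acts transitively on the non-zero covectors of $\PP^N$, which form a variety of dimension $2N$. So for general $g$ only finitely many such $\xi$ lie in $gL$.

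(b) Let $\mu_b\ne0$ be the pull-back of $dz$ to $Z_b$. A {\it configuration} is a triple of distinct points $x_i\in X$, with tangent vectors $v_i$ that are not all zero. Configurations form a variety of dimension $6n$.

Call $g$ {\it good} for a configuration if, for every $b$, the covering $gZ_b$ is \'etale over the $x_i$, and $\sum_i\mu_b(\tilde v_i)\ne0$ for all lifts $\tilde v_i$ of the $v_i$. Because of the Veronese map, three distinct points with tangent directions span a $\PP^5$. So the group moves the three points and the non-zero vectors independently. Hence a general $g$ is good for a given configuration.

Counting dimensions, we see that any $6n+1$ of our $g_i$ include a good one for every configuration.

In a term $X'$ of $\mathfrak r$, at least $6n+1$ factors map to the same elliptic curve. Let $V$ be spanned by their forms $\mu_b$. Any subvariety of $X'$ has a smooth dense open subset $Z$ that is unramified over $X$. Three general points of a curve in $Z$ have distinct images in $X$. A non-zero element of $\oplus T_{x_i}Z$ annihilated by $V$ would then give a configuration with no good $g_i$ among those factors. So $V$ is rich.
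\end{proof}

\subsection{}\label{cancel} By \eqref{rel}, \ref{exist} and \ref{cousin}, we have $\deg\Delta=0$ for every datum. It follows that $\Delta(M)$ depends, up to canonical isomorphism, only on the class of $M$ in the Grothendieck group.

Indeed, consider the holonomic modules with characteristic variety in a fixed conic Lagrangian. By 1.1(a), $\Delta$ is a morphism from the fundamental groupoid of their $K$-theory to lines. By d\'evissage, $K_1$ is generated by scalar automorphisms of simple modules. These act trivially on lines of degree 0.

For adapted $\mathfrak p$, formula \eqref{rel} and 1.1(d) thus give a canonical isomorphism
\begin{equation}\label{desc}
\Delta(M)_{Y,\nu}=\bigotimes_a\Delta(M_a)_{\pi_a^{-1}Y,\pi_a^*\nu}^{\otimes n_a}.
\end{equation}
It is compatible with families and with fiber products of virtual coverings.

\begin{lem} The isomorphism \eqref{desc} identifies $\rhe(M)$ with $\bigotimes\rhe(M_a)^{n_a}$ in each of two cases: when the datum is isolated with respect to $S_{\mathfrak p}$, and when $X$ is rich.
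\end{lem}
\begin{proof} In the first case we may pass to an \'etale neighborhood of a point, and use the isomorphism (C2). It identifies the pulled-back modules and forms, and therefore the trivializations of \ref{isol}. It also induces an isomorphism of direct images that realizes \eqref{rel}. By the above, the resulting isomorphism of lines is \eqref{desc}.

In the second case, carry out \ref{cousin} on $X$ with $S_{\mathfrak p}$ in place of $S$, and on the $X_a$ with the same $V$. By the first case, \eqref{desc} respects the gluing maps of the bundles $\CL$, and their normalizations. Now apply the uniqueness in \ref{cousin}(b).
\end{proof}

\subsection{}{\it Proof of the theorem.} Given a datum, choose a rich adapted $\mathfrak p$. Define $\rhe_{\mathfrak p}$ as the trivialization $\bigotimes\rhe(M_a)^{n_a}$ of \eqref{desc}.

Let $\mathfrak p'$ be another choice, and take $\mathfrak r$ as in \ref{exist}, very general with respect to both. Apply the lemma in \ref{cancel} to the terms of $\mathfrak p$, of $\mathfrak r$, and of $\mathfrak p'$. We get
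$$\rhe_{\mathfrak p}=\rhe_{\mathfrak p\times\mathfrak r}=\rhe_{\mathfrak r}=\rhe_{\mathfrak p'\times\mathfrak r}=\rhe_{\mathfrak p'} .$$
This common value is $\rhe$. By the same lemma it agrees with the earlier definitions.

Properties (i) and (ii) follow from \ref{cousin}. One uses a covering adapted to all the modules in question, and to the smaller $Y$. A rich adapted covering remains so after an \'etale pull-back.

For (iii), choose $\mathfrak p$ adapted to one member of the family. Near that member, enlarge $Y$ to a cluster with respect to $S_{\mathfrak p}$, as in \ref{cousin}(a). By (ii) this does not change $\rhe$. Now $\mathfrak p$ is adapted to all nearby members, and \ref{cousin} applies to each $X_a$.

For (iv), we may take $Y=X$ by (ii), and use the covering $\mathfrak r$. By \ref{prod}, each $\rhe(M_a)$ is the determinant of the period isomorphism of $(X_a,M_a)$. The period isomorphism is compatible with extensions and with projective direct images. So \eqref{rel} gives $\rhe(M)=\det\rho$.

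Finally we prove (v). On curves, the given isomorphism is compatible with extensions and finite direct images, hence with \eqref{desc}. By \ref{v} it equals ours.

Let $\pi:X'\to X$ be finite and $\nu$ closed. Pull a very general $\mathfrak r$ back to $X'$. Part (a) of the proof in \ref{exist} applies with $(X',M')$ in place of $(X_a,M_a)$. It shows that the pull-back is an adapted virtual covering. Its terms are finite over those of $\mathfrak r$, so they are rich. The assertion follows from base change and \ref{v}. \hfill$\square$

\end{document}
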